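\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\bu}{\mathbf u}
\newcommand{\im}{{\rm i}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\numberwithin{equation}{section}

\begin{document}

\title{On large energy stabilization in the NLKG\\ with a generic trapping potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

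\begin{abstract}
We study the complex valued finite energy solutions of the defocusing cubic nonlinear Klein Gordon equation (NLKG) in $\R^3$ with a potential, without any restriction of size or symmetry. When the potential is the sum of an arbitrarily weak repulsive short range tail and of a generic Schwartz function, we prove soliton resolution: every solution splits, in the energy norm, into a single standing wave and a free wave. For a generic short range potential, with no sign condition on the tail, we prove that the standing waves attract every solution in the local energy norms and in $L^p$. No spectral hypothesis and no Fermi Golden Rule is assumed.
\end{abstract}

\section{Introduction}

The subject of this paper is the long time behavior of the solutions of
\begin{equation}\label{eq:KG}
\ddot u-\Delta u+m^2u+Vu+|u|^2u=0,\qquad \bu(0)\in\E:=H^1(\R^3,\mathbb C)\times L^2(\R^3,\mathbb C),
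\end{equation}
where $\bu=(u,\dot u)$, $m>0$, and $V$ is real valued, smooth and vanishes at infinity. The energy and the charge,
\begin{equation*}
E(\bu)=\int |\dot u|^2+|\nabla u|^2+(m^2+V)|u|^2+\tfrac12|u|^4,\qquad Q(\bu)=\Im\int \dot u\,\overline u,
\end{equation*}
are conserved, and all solutions are global and bounded in $\E$.

Eigenvalues of $-\Delta+V$ in $(-m^2,0)$ give localized quasi periodic solutions of the linear equation. Those with one frequency have a nonlinear counterpart, the \emph{standing waves} $e^{\im\omega t}\phi$, where $\omega\in\R$ and $\phi\in H^1$ solves
\begin{equation}\label{eq:sw}
(-\Delta+V+m^2-\omega^2)\phi+|\phi|^2\phi=0 .
\end{equation}
We allow $\phi=0$. The soliton resolution conjecture predicts that, generically, everything else is radiated away.

For small solutions and Schwartz potentials this was shown by Cuccagna, Maeda and Phan \cite{CMP}, following the work of Soffer and Weinstein \cite{SW} and of Bambusi and Cuccagna \cite{BC} on real solutions. They assume that the eigenvalues are simple, that suitable nonresonance conditions hold, and that a Fermi Golden Rule (FGR) is satisfied. Our aim is to reach the same conclusion for solutions of any size.

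We use two classes of potentials. Here $\jb x=\sqrt{1+|x|^2}$ and $\mathcal S=\mathcal S(\R^3,\R)$.
\begin{itemize}
\item[(H1)] $V\in U+\mathcal S$, where $U=\gamma\jb x^{-a}$, with fixed $\gamma>0$ and $a=2-\delta$, $0<\delta\le1/100$.
\item[(H2)] $V\in\mathcal V_\beta$ for a fixed $\beta\in(1,2)$. This is the space of smooth real functions such that $\jb x^\beta\partial^\mu V\to0$ at infinity for all $\mu$, with the seminorms $\|\jb x^\beta\partial^\mu V\|_{L^\infty}$.
\end{itemize}
Both classes are complete metric spaces. The constant $\gamma$ can be as small as we like, and the depth of $V$ and the number of eigenvalues are unrestricted. Our main result is the following.

\begin{theorem}\label{thm:main}
There is a dense $G_\delta$ set $\mathcal G\subset U+\mathcal S$ with the following property. For $V\in\mathcal G$ and for every solution of \eqref{eq:KG} there exist a solution $(\phi,\omega)$ of \eqref{eq:sw} and $\bu_+\in\E$ such that
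\begin{equation}\label{eq:res}
\lim_{t\to+\infty}\ \inf_{\vartheta\in\R}\ \|\bu(t)-e^{\im\vartheta}(\phi,\im\omega\phi)-S(t)\bu_+\|_{H^1\times L^2}=0,
\end{equation}
where $S(t)$ is the group of the free equation $\ddot w-\Delta w+m^2w=0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $V\in\mathcal G$. Every solution which is periodic or almost periodic in $\E$ is a standing wave. For every real solution, $\bu(t)-S(t)\bu_+$ converges in $\E$ to a stationary solution. If $-\Delta+V+m^2\ge0$, all real solutions scatter.
\end{corollary}

Without a sign condition at infinity we obtain convergence in weaker norms.

\begin{theorem}\label{thm:attr}
For $V$ in a dense $G_\delta$ subset of $\mathcal V_\beta$ the following holds. For every solution of \eqref{eq:KG} and every sequence $t_j\to+\infty$ there exist a subsequence and a solution $(\phi,\omega)$ of \eqref{eq:sw} such that $\bu(t_j)\to(\phi,\im\omega\phi)$ in $H^1_{loc}\times L^2_{loc}$, and $u(t_j)\to\phi$ in $L^p(\R^3)$ for $2<p<6$.
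\end{theorem}

The small data theory has advanced considerably since \cite{CMP}: see \cite{LLY} for decay rates, \cite{LP} for quadratic nonlinearities and \cite{CDKP} for dimension one. It rests on expansions around $0$ and on a FGR. For large data, the statement in Theorem \ref{thm:attr} is the global attraction conjectured by Komech, see \cite{Ko}. To our knowledge, the published proofs of it for Klein Gordon equations concern nonlinearities which are concentrated at finitely many points or are of mean field type, see \cite{KK,Ko}. For the defocusing Schr\"odinger equation with a potential, Tao \cite{T2} found a compact attractor for radial solutions in high dimension, without identifying its elements. Soliton resolution is known for radial energy critical wave equations, see \cite{DKM} and, with a potential, \cite{JLX}. The channels of energy used there are not available for $m>0$.

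Let us explain heuristically what replaces the FGR. Suppose that $u$ stays localized for all times and view $Vu+|u|^2u$ as a source. At frequencies $|\tau|>m$ this source does not radiate, so all of its multipole moments vanish. Now let $V$ contain a small ripple $W$, which oscillates like a spherical harmonic of high degree $\ell$ and lies just inside a large sphere $|x|=\rho$. The $\ell$-th moment of $Wu$ is proportional to the time Fourier transform $\widehat u(\tau)$ on that sphere. The nonlinear term is smoother than $Wu$, and its $\ell$-th moment should be too small to compensate. Hence $\widehat u(\tau)$ must be small on the sphere. This is reminiscent of the principle that corners always scatter \cite{BPS}. The difficulty is that the moment carries the weight $(|x|/\rho)^\ell$, while the nonlinearity acts on the whole space.

The proof is organized as follows. In Sect.~\ref{sec:attr} we show that under (H1) all limits of time translates of a solution are smooth and rapidly decaying. As in \cite{T2}, the tool is a virial identity with steep weights. Sections \ref{sec:ang} and \ref{sec:rig} are the core of the paper. In the first we bound the high moments of the nonlinearity, by means of a Carleman estimate and of analytic norms of Foias--Temam type \cite{FT} in the angular variables. In the second we use the ripples to prove that generically the limits are standing waves. The last step there, from bounded time spectrum to a single frequency by the Titchmarsh theorem, is an idea of Komech and Komech \cite{KK}, which Comech \cite{Co} extended to local nonlinearities. In Sect.~\ref{sec:sel} we single out one standing wave. Convergence in the energy norm is proved in Sect.~\ref{sec:disp}, by adapting the double Duhamel argument of Tao \cite{T1}.

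Some questions remain open. We do not treat $\gamma=0$, because we need the tail $U$ to suppress slowly decaying waves at the thresholds $\pm m$. Thus Theorem \ref{thm:main} does not contain the theorem in \cite{CMP}. We also give no criterion for a given $V$ to lie in $\mathcal G$, no rate of convergence, and no information on which standing wave is selected.

\section{Notation, limit solutions and the attractor}\label{sec:attr}

\subsection{Notation}
\begin{itemize}
\item We write $r=|x|$, $\theta=x/r$, $\Box=\partial_t^2-\Delta$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\R^3)}$.
\item $\chi$ is a fixed smooth nondecreasing function, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$.
\item For an integer $s\ge3$ we always set $\sigma=s+1/4$ and $\|W\|_{(\sigma)}=\|\jb x^\sigma W\|_{H^\sigma}$. These norms define the topology of $\mathcal S$.
\item A solution is \emph{bounded by $M$} if $\sup_{t\in\R}\|\bu(t)\|_\E\le M$.
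\item $u_j\to u$ means convergence in $C(\R,L^2_{loc})$, and $\dist$ is a metric for it. $\mathcal Z$ is the closed set of the $u$ such that $\dot u=\im\omega u$ for some $\omega\in\R$.
\end{itemize}

\subsection{Limit solutions}

In this subsection we only assume that $V\in C^1$ and
\begin{equation}\label{eq:V}
|V|+|\nabla V|\le K\jb x^{-\beta},\qquad 1<\beta<2 .
\end{equation}
Solutions are bounded by $M$, and constants may depend on $M,K,\beta$. Since $\Box u\in L^\infty L^2$, the Strichartz estimates for the wave equation give
\begin{equation}\label{eq:locstr}
\sup_{t_0}\|u\|_{L^4([t_0,t_0+1],L^{12})}\lesssim1 .
\end{equation}
Suppose that the $V_j$ satisfy \eqref{eq:V} and converge locally uniformly to $V$. By the Ascoli theorem, any corresponding sequence of solutions $u_j$ has a subsequence converging to a solution $u$ for $V$. Along it $\bu_j(t)\rightharpoonup\bu(t)$ in $\E$ for each $t$ and, by \eqref{eq:locstr}, $|u_j|^2u_j\to|u|^2u$ in $L^2_{loc}(\R^4)$. A \emph{limit solution} of $u$ is a limit of $u(t_j+\cdot)$ with $t_j\to+\infty$.

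For a bounded radial weight $f$ let
\[
\M(t)=-\Re\int\overline{\dot u}\,\big(2fu_r+(f'+2f/r)u\big)\,dx .
\]
The Morawetz identity, which extends to finite energy solutions by approximation, reads
\begin{equation}\label{eq:mor}
\dot\M=\int 2f'|u_r|^2+\frac{2f}{r}(|\nabla u|^2-|u_r|^2)-\Big(fV_r+\frac{f'''}2+\frac{2f''}r\Big)|u|^2+\Big(\frac{f'}2+\frac fr\Big)|u|^4 .
\end{equation}
Unless otherwise stated, $f=(r/(L+r))^n$ with $L\ge1$ and an integer $n\ge5$. Then
\[
f'=\frac{nLf}{r(L+r)},\quad r^2f'\le nL,\quad r|f''|+r^2|f'''|\lesssim f',\quad \partial_Lf=-\frac{rf'}L .
\]
Therefore $|\M|\lesssim \|f\nabla u\|_2+L^{-1}$ and $|\partial_L\M|^2\lesssim L^{-1}\int f'(|\nabla u|^2+r^{-2}|u|^2)$. For a Lipschitz function $L=L(t)$ we deduce from \eqref{eq:mor} that
\begin{equation}\label{eq:vir}
\dot\M\ge c\int f'|\nabla u|^2-\int f\,(V_r+Cr^{-3})|u|^2-C\dot L^2/L .
\end{equation}
Both \eqref{eq:mor}, without its last term, and \eqref{eq:vir} also hold for the linear equation.

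\begin{lemma}\label{lem:lim}
Let $u(t_j+\cdot)\to\Phi$ with $t_j\to+\infty$, and set $\alpha=(\beta-1)/2$.
\begin{itemize}
\item[\textup{(1)}] For all $L\ge1$ and all bounded intervals $I$ we have, with $C=C(M,K,\beta)$,
\begin{equation}\label{eq:NR}
\int_I\int_{L<r<2L}|\nabla\Phi|^2\,dx\,dt\le C\,(L^{1-\alpha}+|I|L^{-\alpha}).
\end{equation}
\item[\textup{(2)}] $\bu(t_j)\to(\Phi(0),\dot\Phi(0))$ in $H^1_{loc}\times L^2_{loc}$.
\item[\textup{(3)}] $u(t_j)\to\Phi(0)$ in $L^p$ for $2<p<6$. Consequently
\begin{equation}\label{eq:small}
\lim_{R\to\infty}\limsup_{t\to+\infty}\|u(t)\|_{L^p(r>R)}=0 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(1) Take $n=5$. The second integral in \eqref{eq:vir} is $O(L^{-\beta})$. On an interval $[T_1,T_2]$ choose
\[
L(t)=\big(L_0^{1+\alpha}+\min(t-T_1,T_2-t)\big)^{1/(1+\alpha)} .
\]
Then $\dot L^2/L\lesssim L^{-\beta}$ and $\int L^{-\beta}dt\lesssim L_0^{-\alpha}$. So, at the constant scale $L_0$, we have $\M(T_2)\ge\M(T_1)-CL_0^{-\alpha}$ whenever $T_2>T_1$. It follows that the upper and lower limits of $\M$ at $+\infty$ differ by $O(L_0^{-\alpha})$. Now integrate \eqref{eq:vir} over $t_j+I$ with $L$ constant, and use $f'\gtrsim1/L$ for $L<r<2L$. We find that $\limsup_j\int_{t_j+I}\int_{L<r<2L}|\nabla u|^2$ obeys the bound in \eqref{eq:NR}. This implies (1).

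(2) Let $d_j=u(t_j+\cdot)-\Phi$ and $\varphi=1-\chi(r/2L)$. Then $\Box(\varphi d_j)=-2\nabla\varphi\cdot\nabla d_j+o(1)$ in $L^1([-5L,0],L^2)$. By the strong Huygens principle, the data of $\varphi d_j$ at time $-5L$ do not affect the ball $r<L$ at time $0$. The energy inequality and the previous step give
\[
\limsup_j\|\nabla_{t,x}d_j(0)\|^2_{L^2(r<L)}\lesssim\limsup_j\frac1L\int_{-5L}^0\int_{L<r<2L}|\nabla d_j|^2\lesssim L^{-\alpha}.
\]
Now let $L\to\infty$.

(3) By Lions' vanishing lemma, it is enough to show that $\Psi=0$ if $|x_j|\to\infty$ and $u(t_j+\cdot,x_j+\cdot)\to\Psi$. Such a $\Psi$ solves \eqref{eq:KG} with $V=0$. Hence, by \cite{Br,GV}, it is asymptotic in $\E$ to a free wave as $t\to-\infty$. Let $w$ be a free wave with Schwartz data and $w_j=w(\cdot-t_j,\cdot-x_j)$. We have $V\in L^q$ for some $q\in[2,3)$, so dispersion gives
\[
\Big|\frac d{dt}\int\dot u\,w_j-u\,\dot w_j\Big|\le\int(|V||u|+|u|^3)|w_j|\lesssim\jb{t-t_j}^{-3/q}.
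\]
At $t=0$ the pairing on the left tends to $0$ as $j\to\infty$. Integrating over $[0,t_j-T]$, we see that the pairing of $\Psi$ and $w$ at time $-T$ is $O(T^{1-3/q})$. So the asymptotic free wave vanishes, and $\Psi$ has zero energy.
\end{proof}

\subsection{The attractor}

\begin{definition}
$\A(V,M)$ is the set of solutions $\Phi$ of \eqref{eq:KG} which are bounded by $M$ and satisfy \eqref{eq:NR}, for all $L$ and $I$, with some $C>0$ and some $\alpha>0$.
\end{definition}

This set contains all limit solutions of solutions bounded by $M$. In particular it contains the standing waves bounded by $M$.

\begin{proposition}\label{prop:attr}
Let $\|V-U\|_{(\sigma)}\le K$. For all $N$, all $u\in\A(V,M)$ and all $t$,
\begin{equation}\label{eq:apriori}
\|\jb x^Nu(t)\|_{H^{s+1}}+\|\jb x^N\dot u(t)\|_{H^{s-1}}+\|\jb x^N\ddot u(t)\|_{H^{s-1}}\le C(N,s,M,K).
\end{equation}
If $\|V_j-V\|_{(\sigma)}\to0$ and $u_j\in\A(V_j,M)$, a subsequence converges locally uniformly in $\R^4$ to an element of $\A(V,M)$.
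\end{proposition}

\begin{proof}
The last claim follows from \eqref{eq:apriori}, which passes to limits and implies \eqref{eq:NR}.

\emph{Decay.} For large $r$ we have $-V_r\gtrsim r^{-1-a}\gg r^{-3}$. For bounded $r$ we have $fr^{-3}\lesssim L^{-n}$. Choose
\begin{equation}\label{eq:L}
L(t)=\big(L_0^{n+1}+(t-t_0)^2\big)^{1/(n+1)},\quad\text{so that}\quad |\dot L|+|\ddot L|\lesssim L^{(1-n)/2}.
\end{equation}
Then \eqref{eq:vir} shows that every solution bounded by $M$ satisfies
\begin{equation}\label{eq:P}
\int_{T_1}^{T_2}\!\!\int f'|\nabla u|^2+f\,(r^{-3}+r^{-1-a})|u|^2\lesssim|\M(T_1)|+|\M(T_2)|+L_0^{(1-n)/2}.
\end{equation}
For $u\in\A(V,M)$ we claim that $T^{-1}\int_T^{2T}\|f\nabla u\|_2^2\,dt\to0$ as $T\to\infty$. In a fixed ball $r\le R$ we have $f\to0$. The region $R\le r\le4T$ contributes $O(R^{-\alpha})$, by a dyadic sum of \eqref{eq:NR}. The region $r\ge4T$ is controlled by the energy in $r\ge2T$ at time $0$. This proves the claim, and the same holds for negative times.

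Hence the boundary terms in \eqref{eq:P} tend to $0$ along suitable sequences $T_1\to-\infty$, $T_2\to+\infty$. Thus $\int_{t_0}^{t_0+1}\int_{L_0<r<2L_0}|u|^2\lesssim L_0^{3+(1-n)/2}$. Since $n$ is arbitrary and $\dot u\in L^\infty L^2$, we get $\|\jb x^Nu(t)\|_2\le C(N,M,K)$.

\emph{Regularity.} Let $F=\Box u=-(m^2+V+|u|^2)u$. Then $\jb x^NF\in L^\infty L^1$ for all $N$. The advanced solution of the wave equation with a source in $C_c^\infty(\R^4)$ has bounded derivatives and is supported where $|t+r|\le C$. Testing the equation against it, we obtain
\[
u(t)=\int_{-\infty}^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}F(t')\,dt' .
\]
Suppose that for some $k\ge0$ and all $N$ the function $\jb x^NF$ is bounded in $L^1([t_0,t_0+1],H^k)$, uniformly in $t_0$. The part of $F$ with $\jb x\sim2^j$ affects $u(t)$ in the ball $r<R$ only through times $t-t'\lesssim R+2^j$. So the $H^{k+1}$ norm of $u(t)$ in this ball is $O(R^2)$. Interpolating with the decay in $L^2$, we get $\jb x^Nu\in L^\infty H^{k'}$ for all $N$ and all $k'<k+1$.

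By \eqref{eq:locstr}, $|u|^2u$ is bounded in $L^2W^{1,3/2}\subset L^2H^{1/2}$ on unit intervals. By interpolation with the decay, we can start from any $k<1/2$. Then $u\in L^\infty L^p$ for all $p<\infty$, which allows any $k<1$. From there on we use that $H^k$ is an algebra for $k>3/2$, and we reach $k=\sigma$ in finitely many steps. This gives the bound on $u$. The bound on $\ddot u$ follows from the equation, and the one on $\dot u$ by interpolation in $t$.
\end{proof}

\section{The high multipoles of the nonlinearity}\label{sec:ang}

Let $\Pi_\ell$ be the projection on the spherical harmonics of degree $\ell$, and $\nu=\ell+1/2$. We set $y=\log r$, $\psi=r^{1/2}u$ and $\psi_\ell=\Pi_\ell\psi$. Then \eqref{eq:KG} becomes
\begin{equation}\label{eq:mode}
\mathcal L_\ell\psi_\ell=-r^{5/2}\Pi_\ell\big((V-U)u+|u|^2u\big),\qquad \mathcal L_\ell=-\partial_y^2+\nu^2+r^2(U+m^2+\partial_t^2).
\end{equation}
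We use the norms
\[
\tn g_q=\sup_{t_0}\|g\|_{L^q([t_0,t_0+1]\times\R_y,\,L^2(S^2))},\qquad \tn g_{q,\rho}=\tn{1_{r\ge\rho}\,g}_q .
\]

\begin{lemma}[Carleman estimate]\label{lem:carl}
There are $\Lambda,R_0,C\ge1$, depending only on $m$ and $U$, with the following property. Let $g$ vanish for $r\le R$, where $R\ge R_0$, and let $\tn{r^N\partial^\mu_{t,y} g}_2<\infty$ for $|\mu|\le2$ and all $N$. Assume
\begin{equation}\label{eq:Gamma}
p\ge\Lambda\quad\text{and}\quad\Gamma(r):=\nu^2-p^2-p-\tfrac12r^3U'(r)\ge\Lambda p\ \text{ for }r\ge R .
\end{equation}
Then
\begin{equation}\label{eq:carl}
\tn{r^{p-3}g}_6+\tn{r^{p-3}g_y}_2+p\,\tn{r^{p-3}g}_2\le C\,\tn{r^p\mathcal L_\ell g}_2 .
\end{equation}
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of $L^2(dt\,dy)$. We have $r^p\mathcal L_\ell r^{-p}=\mathcal B+2p\partial_y$, where $\mathcal B=\mathcal L_\ell-p^2$ is symmetric, and
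\[
[\partial_y,\mathcal B]=2(\mathcal B+\partial_y^2-\nu^2+p^2)+r^3U' .
\]
Expanding the square, we find for $z$ supported in $r\ge R$
\begin{equation}\label{eq:id}
\|(\mathcal B+2p\partial_y)z\|^2=\|(\mathcal B-2p)z\|^2+4p(p+1)\|z_y\|^2+4p\|\Gamma^{1/2}z\|^2 .
\end{equation}
Pairing $(\mathcal B-2p)z$ with $r^{-2}z$ gives $\|z_t\|\lesssim\|(\mathcal B-2p)z\|+\|z_y\|+\|\Gamma^{1/2}z\|$. Hence
\begin{equation}\label{eq:id2}
\|z_t\|+p\|z_y\|+\sqrt\Lambda\,p\|z\|\lesssim\|r^p\mathcal L_\ell(r^{-p}z)\|,
\end{equation}
with a constant depending only on $m$ and $U$.

Take $z=r^pwg$ with $w=(r^6+(t-t_0)^2)^{-1/2}$. We have $|w_y|+|w_{yy}|\lesssim w$ and $|w_t|+|w_{tt}|\lesssim r^{-3}w$. Therefore
\[
|r^p[\mathcal L_\ell,w]g|\lesssim|z_y|+p|z|+r^{-1}|z_t| .
\]
For $\Lambda$ and $R_0$ large this is absorbed by the l.h.s. of \eqref{eq:id2}. What remains on the right is $\|r^pw\mathcal L_\ell g\|\lesssim\tn{r^p\mathcal L_\ell g}_2$. Since $w\sim r^{-3}$ for $|t-t_0|\le1$ and $H^1(\R^2)\subset L^6$, we obtain \eqref{eq:carl}.
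\end{proof}

We fix $b=\delta/2$, $A=\Lambda+7$, and an integer $s_0$ such that $2b(s_0-3)\ge4A+1$.

\begin{proposition}\label{prop:mult}
Given $s\ge s_0$, $M$ and $K$, there are $\rho_*$ and $C$ with the following property. If $\rho\ge\rho_*$, $\|V-U\|_{(\sigma)}\le K$, $V=U$ for $r\ge\rho$, and $u\in\A(V,M)$, then for all $\ell$ and $t_0$
\begin{equation}\label{eq:mult}
\int_{t_0}^{t_0+1}\!\!\int_\rho^\infty r^4\,(r/\rho)^\ell\,\|\Pi_\ell(|u|^2u)\|_{L^2(S^2)}\,dr\,dt\le C\nu^{-s-1}.
\end{equation}
\end{proposition}

\begin{proof}
For a real parameter $\lambda\ge0$ set
\[
k=k_\ell=\min(\ell,\lambda),\qquad \varpi_\ell=(r/\rho)^{k}(\nu+r^b)^s\,r^{-A},\qquad X(\lambda)=\sup_\ell\tn{\varpi_\ell\psi_\ell}_{6,\rho}.
\]
The constants below do not depend on $\ell,\lambda,\rho$. By \eqref{eq:apriori}, $X$ is finite and continuous in $\lambda$, and $X(0)\lesssim\rho^{-1}$. By \eqref{eq:apriori} and \eqref{eq:mode} we also have
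\begin{equation}\label{eq:inner}
\tn{1_{\rho/2\le r\le\rho}\,(|\psi_\ell|+|\partial_y\psi_\ell|+|\mathcal L_\ell\psi_\ell|)}_2\lesssim\nu^{-s}\rho^{-s-1}.
\end{equation}
We will show that $X\lesssim\Theta:=\rho^{-1}+X^3$.

\emph{Step 1: the product.} For $r\ge\rho$ we have $\mathcal L_\ell\psi_\ell=-\mathcal N_\ell$, with $\mathcal N_\ell=r\,\Pi_\ell(|\psi|^2\psi)$. Consider a product of three factors of degrees $\ell_1\ge\ell_2,\ell_3$. It contributes to $\mathcal N_\ell$ only if $|\ell-\ell_1|\le\ell_2+\ell_3$. In that case $\nu\le3\nu_1$ and $k_\ell\le k_{\ell_1}+k_{\ell_2}+k_{\ell_3}$, so
\[
\varpi_\ell\lesssim\varpi_{\ell_1}\varpi_{\ell_2}\varpi_{\ell_3}\,(\nu_2\nu_3)^{-3}\,r^{2A-2b(s-3)}.
\]
We bound the last two factors in $L^\infty(S^2)$, at the cost $(\nu_2\nu_3)^{1/2}$. For given $\ell_2,\ell_3$ there are $O(\nu_2\nu_3)$ choices of $\ell_1$. The resulting sum converges, and H\"older's inequality in $(t,y)$ gives
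\begin{equation}\label{eq:prod}
\tn{r^{2A}\varpi_\ell\mathcal N_\ell}_{2,\rho}\lesssim X^3,\qquad
\nu\,\tn{r^{2A}\varpi_\ell\mathcal N_\ell}_{6/5,\rho}\lesssim X^2\sup_{\ell_1}\nu_1\tn{\varpi_{\ell_1}\psi_{\ell_1}}_{2,\rho}.
\end{equation}

\emph{Step 2: the region $\rho\le r\le R$, where $R=\max(\rho,\nu^{1/b})$.} We may assume $\nu>\rho^b$, so that $\nu$ is large. Then $p=\min(k+\Lambda,\nu-\Lambda-1)$ satisfies \eqref{eq:Gamma}, and $k-\Lambda-1\le p\le k+\Lambda$. Apply \eqref{eq:carl} to $\chi(r/\rho)\psi_\ell$ and divide by $\rho^p$. By \eqref{eq:inner} and \eqref{eq:prod} the r.h.s. is $O(\nu^{-s}\Theta)$. With $e=\nu^s(r/\rho)^kr^{-\Lambda-4}$ we get
\begin{equation}\label{eq:step2}
\tn{e\psi_\ell}_{6,\rho}+\tn{e\,\partial_y\psi_\ell}_{2,\rho}+p\,\tn{e\psi_\ell}_{2,\rho}\lesssim\Theta .
\end{equation}
Notice that $\varpi_\ell\lesssim e$ for $\rho\le r\le R$.

\emph{Step 3: the region $r\ge R$.} Now take $p=k+bs$. This may exceed $\nu$, and here we need the tail $U$. We have $p^2+p+\Lambda p-\nu^2\lesssim\nu\le R^b$, while $-r^3U'\gtrsim R^{2b}$ for $r\ge R/2$. So \eqref{eq:Gamma} holds for $r\ge R/2$ if $\rho_*$ is large. Apply \eqref{eq:carl} to $\chi(r/R)\psi_\ell$ and divide by $\rho^k$. The weight on the r.h.s. is then $(r/\rho)^kr^{bs}$.

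By \eqref{eq:inner}, the region $r\le\rho$ contributes $O(\rho^{-1})$. By \eqref{eq:prod}, $\mathcal N_\ell$ contributes $O(X^3)$. If $R>\rho$, the commutator with the cutoff has a part in $\rho\le r\le R$. There $r^{bs}\le\nu^s$, so by \eqref{eq:step2} this part contributes $O(R^{\Lambda+4}\Theta)$. For $r\ge R$ we have $\varpi_\ell\lesssim R^{-\Lambda-4}(r/\rho)^kr^{bs-3}$. Thus
\begin{equation}\label{eq:step3}
\tn{\varpi_\ell\psi_\ell}_{6,R}+p\,\tn{\varpi_\ell\psi_\ell}_{2,R}\lesssim\Theta .
\end{equation}

\emph{Step 4: conclusion.} By \eqref{eq:step2} and \eqref{eq:step3} we have $X\lesssim\rho^{-1}+X^3$. For $\rho_*$ large, continuity in $\lambda$ gives $X(\lambda)\lesssim\rho^{-1}$ for all $\lambda$. So we can take $k_\ell=\ell$ for all $\ell$. Then $p\ge\nu/2$ in both steps, and we get $\nu\tn{\varpi_\ell\psi_\ell}_{2,\rho}\lesssim1$. The second bound in \eqref{eq:prod} yields $\tn{r^A(r/\rho)^\ell\mathcal N_\ell}_{6/5,\rho}\lesssim\nu^{-s-1}$. Since $\Pi_\ell(|u|^2u)=r^{-5/2}\mathcal N_\ell$ and $A\ge3$, H\"older's inequality gives \eqref{eq:mult}.
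\end{proof}

\section{Generic rigidity}\label{sec:rig}

By a \emph{probe of radius $\rho$} we mean a functional
\[
\mathcal F(u)=\int_\R Z(t)\int_{\mathcal C}h(\theta)\,u(t,\rho\theta)\,d\theta\,dt,\qquad Z(t)=\int e^{\im\tau t}\zeta(\tau)\,d\tau .
\]
Here $\mathcal C\subset S^2$ is a great circle with normalized length, $h\in C^\infty(S^2,\R)$, and $\zeta\in C_c^\infty(\{\tau^2>m^2+\gamma\})$. Probes are continuous along the convergent sequences of Proposition \ref{prop:attr}.

\begin{lemma}\label{lem:ripple}
Let $s,M,K,\rho_*$ be as in Proposition \ref{prop:mult}, and let $\mathcal F$ be a probe of radius $\rho\ge\rho_*$. Let $V$ be smooth, with $\|V-U\|_{(\sigma)}<K$ and $V=U$ for $r\ge\rho$. For every $\epsilon>0$ there is a real $W\in C_c^\infty(\{r<\rho\})$ such that $\|W\|_{(\sigma)}<\epsilon$ and $|\mathcal F(u)|<\epsilon$ for all $u\in\A(V+W,M)$.
\end{lemma}

\begin{proof}
Choose coordinates in which $\mathcal C=\{\theta_3=0\}$, and let $Y_\ell=c_\ell(\theta_1+\im\theta_2)^\ell$ be normalized in $L^2(S^2)$. Fix a nonzero $\eta\in C_c^\infty((0,1))$ with $\eta\ge0$, and set
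\[
W_\ell=\epsilon_1\,\ell^{1/2-\sigma}\,\eta(\ell(\rho-r))\,h(\theta)\Re Y_\ell(\theta).
\]
We have $\|W_\ell\|_{H^j}\lesssim\epsilon_1\ell^{j-\sigma}$ for integer $j$. By interpolation we can fix $\epsilon_1>0$ so that $\|W_\ell\|_{(\sigma)}<\epsilon$ and $\|V+W_\ell-U\|_{(\sigma)}\le K$ for all $\ell$. We show that $W=W_\ell$ works for $\ell$ large. All estimates are uniform in $\ell$ and in $u\in\A(V+W_\ell,M)$.

For $\tau$ in the support of $\zeta$, the function $q(r)=\tau^2-m^2-U(r)$ is increasing and bounded below by a positive constant. Let $z(r,\tau)$ solve
\[
z''+\frac{2\ell+2}r\,z'+qz=0,\qquad z(0)=1,\quad z'(0)=0 .
\]
The quantity $z^2+(z')^2/q$ is nonincreasing in $r$. The same energy estimate, applied to the equations for $\partial_\tau z$ and $\partial_\tau^2z$, gives $|\partial_\tau^jz|+|\partial_\tau^jz'|\lesssim\jb r^j$ for $j\le2$. From $(r^{2\ell+2}z')'=-r^{2\ell+2}qz$ we then get $\partial_\tau^j(z-1)=O(1/\ell)$ for $r\le\rho$. So $Z_\ell(t,r)=\int e^{\im\tau t}\zeta(\tau)z(r,\tau)\,d\tau$ satisfies
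\begin{equation}\label{eq:Z}
|Z_\ell|\lesssim\jb r^2\jb t^{-2},\qquad\text{and}\qquad|Z_\ell-Z|\lesssim\ell^{-1}\jb t^{-2}\ \text{ for }r\le\rho .
\end{equation}
The function $w_\ell=Z_\ell\,(r/\rho)^\ell\,\overline{Y_\ell}$ solves $(\Box+m^2+U)w_\ell=0$. It decays in $t$ and has polynomial growth in $x$, as do its first derivatives. By \eqref{eq:apriori} we can integrate by parts, and we obtain
\begin{equation}\label{eq:mom}
\iint W_\ell\,u\,w_\ell\,dx\,dt=-\iint\big((V-U)u+|u|^2u\big)w_\ell\,dx\,dt .
\end{equation}

The r.h.s. is $O(\ell^{-s-1})$. For the region $r\le\rho$ this holds because $(V-U)u+|u|^2u$ is bounded in $H^{s+1}$. For the region $r\ge\rho$ it follows from \eqref{eq:mult} and \eqref{eq:Z}.

On the l.h.s. we write $2\overline{Y_\ell}\Re Y_\ell=|Y_\ell|^2+\overline{Y_\ell}^{\,2}$. Tested against a bounded set of Lipschitz functions, the first term converges uniformly to the normalized length on $\mathcal C$, and the second one converges uniformly to $0$. Substituting $r=\rho-\xi/\ell$, we see that the l.h.s. equals
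\[
\epsilon_1\,\ell^{-s-3/4}\big(c\,\mathcal F(u)+o(1)\big),\qquad c=\frac{\rho^2}2\int\eta(\xi)e^{-\xi/\rho}\,d\xi>0 .
\]
Hence $\mathcal F(u)=o(1)$ as $\ell\to\infty$.
\end{proof}

The next lemma is a variant of the theorem in \cite{Co}. We prove it in Appendix \ref{app}.

\begin{lemma}\label{lem:titch}
Assume \textup{(H1)}. If $u\in\A(V,M)$ is annihilated by all probes of radius larger than some $\rho_*$, then $u$ is a standing wave.
\end{lemma}

\begin{proposition}\label{prop:rigid}
There is a dense $G_\delta$ set $\mathcal G_1\subset U+\mathcal S$ such that, for $V\in\mathcal G_1$ and all $M$, the set $\A(V,M)$ consists of standing waves.
\end{proposition}

\begin{proof}
For $M,j\in\mathbb N$, consider the set of $V\in U+\mathcal S$ such that $\dist(u,\mathcal Z)<1/j$ for all $u\in\A(V,M)$. It is open by Proposition \ref{prop:attr}. By the Baire theorem it suffices to prove that it is dense. So we fix $V^0\in U+C_c^\infty$ and $s\ge s_0$, and we show that the set meets every small ball $\mathcal O$ around $V^0$ for the norm $\|\cdot\|_{(\sigma)}$.

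Let $K=\|V^0-U\|_{(\sigma)}+1$, and increase $\rho_*$ so that $V^0=U$ for $r\ge\rho_*$. By Lemma \ref{lem:titch} and compactness, there are $\epsilon>0$ and probes $\mathcal F_1,\dots,\mathcal F_k$, of radii $\rho_*<\rho_1\le\dots\le\rho_k$, such that for $V=V^0$
\begin{equation}\label{eq:cover}
u\in\A(V,M)\ \text{ and }\ \dist(u,\mathcal Z)\ge1/j\quad\Longrightarrow\quad\max_i|\mathcal F_i(u)|>\epsilon .
\end{equation}
By Proposition \ref{prop:attr}, \eqref{eq:cover} holds for all $V\in\mathcal O$ if $\mathcal O$ is small.

We construct smooth potentials $V^1,\dots,V^k\in\mathcal O$ such that $V^i=U$ for $r\ge\rho_i$ and $|\mathcal F_1|,\dots,|\mathcal F_i|<\epsilon$ on $\A(V^i,M)$. Given $V^{i-1}$, we take $V^i=V^{i-1}+W$, with $W$ provided by Lemma \ref{lem:ripple} for $\mathcal F_i$. If $W$ is small enough, the earlier inequalities persist by Proposition \ref{prop:attr}. By \eqref{eq:cover}, $V^k$ belongs to our set.
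\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:attr}]
Choose $U$ with $a>\beta$. Since $C_c^\infty$ is dense in $\mathcal V_\beta$, so is $\mathcal G_1$. Let $\mathcal O_{M,j}$ be the interior of the set of $V\in\mathcal V_\beta$ such that $\dist(\Phi,\mathcal Z)<1/j$ for every limit solution $\Phi$ of a solution bounded by $M$.

We claim that $\mathcal G_1\subset\mathcal O_{M,j}$. Otherwise there are $V_i\to V\in\mathcal G_1$ and corresponding limit solutions $\Phi_i$ with $\dist(\Phi_i,\mathcal Z)\ge1/j$. They satisfy \eqref{eq:NR} with uniform constants. So a subsequence converges to an element of $\A(V,M)\setminus\mathcal Z$, contradicting Proposition \ref{prop:rigid}.

Thus $\bigcap_{M,j}\mathcal O_{M,j}$ is a dense $G_\delta$ set, on which all limit solutions are standing waves. We conclude by Lemma \ref{lem:lim}.
\end{proof}

\section{Selection of one standing wave}\label{sec:sel}

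\begin{proposition}\label{prop:orbit}
There is a dense $G_\delta$ set $\mathcal G_2\subset U+\mathcal S$ such that the following holds for $V\in\mathcal G_2$. Let $\mathcal K\subset\E$ be a connected set of data $(\phi,\im\omega\phi)$ of standing waves, on which $E$ and $Q$ are constant. Then the elements of $\mathcal K$ differ only by constant phases.
\end{proposition}

\begin{proof}
We use the following facts about $-\Delta+V+|\phi|^2$, see \cite{FH}. It has no positive eigenvalues, so $|\omega|\le m$ if $\phi\ne0$. Moreover, in that case
\begin{equation}\label{eq:FH}
\sup\{c\ge0:\ e^{cr}\phi\in L^2\}=\sqrt{m^2-\omega^2}.
\end{equation}

\emph{Step 1: analytic structure.} Let $\mathcal X$ be the space of continuous functions with $\jb x^2\phi$ bounded. For $|\omega|\le m$, the kernel of $G_\omega=(-\Delta+U+m^2-\omega^2)^{-1}$ is positive and is dominated by the one for $U=0$. For large $r$ we have $(-\Delta+U)r^{-4}\ge r^{-6}$. By the maximum principle, $G_\omega$ maps $\jb x^{-6}L^\infty$ into $\jb x^{-4}L^\infty$, and hence compactly into $\mathcal X$. By \eqref{eq:apriori}, equation \eqref{eq:sw} is equivalent to
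\[
\phi+G_\omega\big((V-U)\phi+|\phi|^2\phi\big)=0,\qquad\phi\in\mathcal X .
\]
This equation is real analytic in $\phi$ and $V$, and also in $\omega$ for $|\omega|<m$. Its derivative in $\phi$ is a compact perturbation of the identity. Let $V$ vary in a finite dimensional affine subspace of $U+\mathcal S$, and let either $|\omega|<m$ or $\omega=\pm m$ be fixed. By the Lyapunov--Schmidt reduction, the solutions $(V,\phi,\omega)$ locally form an analytic subset of a finite dimensional manifold. On it, $Q=\omega\|\phi\|_2^2$ and $E=2\omega^2\|\phi\|_2^2-\frac12\|\phi\|_4^4$ are analytic. Along any smooth family of solutions, \eqref{eq:sw} gives
\begin{equation}\label{eq:dE}
dE=2\omega\,dQ+\int|\phi|^2\,dV .
\end{equation}

\emph{Step 2: generic absence of coincidences.} A \emph{coincidence} is a collection of standing waves with the same $E$ and the same $Q$, of one of two types:
\begin{itemize}
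\item[(i)] three nonzero ones, with $|\omega_1|<|\omega_2|<|\omega_3|<m$;
\item[(ii)] two, with $\omega_1=\omega_2\in[-m,m]$ and $|\phi_1|\not\equiv|\phi_2|$.
\end{itemize}
Set $D=\sum c_i|\phi_i|^2$, where $c=(\omega_2-\omega_3,\omega_3-\omega_1,\omega_1-\omega_2)$ in case (i) and $c=(1,-1)$ in case (ii). Then $\sum c_i=\sum c_i\omega_i=0$. Also $D\not\equiv0$, which in case (i) follows from \eqref{eq:FH}.

Split (ii) into the cases $|\omega_1|<m$ and $\omega_1=\pm m$. Say that a coincidence is of class $j$ if its members are bounded by $j$ and all its defining open conditions hold with margin $1/j$, measured in $L^2$ for functions. By Proposition \ref{prop:attr}, the potentials having a coincidence of class $j$ form a closed set. We show that it has no interior point $V^0$.

Suppose that it has one. By compactness there is a finite dimensional space $\mathcal W\subset C_c^\infty(\R^3,\R)$ such that $D\not\perp\mathcal W$ for every coincidence of class $j$ of $V^0+W$, for all small $W\in\mathcal W$. By Step 1, the pairs formed by such a $W$ and such a coincidence are covered by finitely many analytic sets of coincidences, hence by countably many manifolds of coincidences. By Sard's theorem, some small $W$ is a regular value of the projections of all these manifolds to $\mathcal W$. Take a coincidence of class $j$ for this $W$. Every $W'\in\mathcal W$ lifts to a tangent vector there, and \eqref{eq:dE} gives
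\[
\int W'D=\sum c_i\,(dE-2\omega_i\,dQ)=0 .
\]
This is a contradiction. We let $\mathcal G_2$ be the set of potentials without coincidences.

\emph{Step 3: conclusion.} If $0\in\mathcal K$, then $E=Q=0$, and the formulas of Step 1 give $\mathcal K=\{0\}$. Otherwise $\omega$ is continuous on $\mathcal K$. It is constant because (i) is excluded, and then $|\phi|$ is the same function for all elements because (ii) is excluded. So all the profiles lie in the kernel in $\mathcal X$ of one operator $\mathcal H=-\Delta+V+m^2-\omega^2+|\phi|^2$. This kernel has finite dimension by Step 1. On the span of the profiles, the $L^2$ norm is therefore equivalent to the norm $\inf\{C:|\cdot|\le C|\phi|\}$.

Let $\phi_1,\phi_2$ be two nearby profiles, $g=\phi_1+\phi_2$ and $h=\im(\phi_1-\phi_2)$. Then $|h|\le|g|$ pointwise, and $h=\vartheta g$ with $\vartheta$ real on $\{g\ne0\}$. The function $\vartheta^2g=h^2/g$, extended by $0$, is a Lipschitz function of $(g,h)$, so it is in $H^1$. Therefore
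\[
0=\jb{\mathcal Hh,h}-\Re\jb{\mathcal Hg,\vartheta^2g}=\int_{g\ne0}|g|^2|\nabla\vartheta|^2 .
\]
So $h$ is a constant multiple of $g$ on a ball, and by unique continuation everywhere. Thus $\phi_1$ and $\phi_2$ differ by a constant phase. Since $\mathcal K$ is connected, the proof is complete.
\end{proof}

Let $S_U(t)$ be the group of $(\Box+m^2+U)w=0$. From now on we give $\E$ the equivalent norm $\|(w,\dot w)\|^2=\int|\dot w|^2+|\nabla w|^2+(m^2+U)|w|^2$, for which $S_U$ is unitary. The last ingredient does not require genericity.

\begin{proposition}[Asymptotic compactness]\label{prop:comp}
Assume \textup{(H1)}. For every solution $u$ there are $\mathbf v_+,\bu_+\in\E$ such that $S_U(t)\mathbf v_+-S(t)\bu_+\to0$ in $\E$ as $t\to+\infty$, and such that $\mathbf r(t)=\bu(t)-S_U(t)\mathbf v_+$ has the following property. If $t_j\to+\infty$ and $u(t_j+\cdot)\to\Phi$, then $\mathbf r(t_j)\to\mathbf\Phi:=(\Phi(0),\dot\Phi(0))$ strongly in $\E$.
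\end{proposition}

We first deduce the main result from it.

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor}]
Let $V\in\mathcal G:=\mathcal G_1\cap\mathcal G_2$. By Proposition \ref{prop:comp}, $\mathbf r(t)$ approaches the set $\mathcal K$ of its limit points, and $\mathcal K$ is compact and connected. By Proposition \ref{prop:rigid}, $\mathcal K$ consists of data of standing waves. Since $S_U(t)\mathbf v_+\rightharpoonup0$, Lemma \ref{lem:lim}(3) gives
\[
E(\bu)=E(\mathbf\Phi)+\|\mathbf v_+\|^2,\qquad Q(\bu)=Q(\mathbf\Phi)+Q(\mathbf v_+)\qquad\text{for all }\mathbf\Phi\in\mathcal K .
\]
So Proposition \ref{prop:orbit} applies, and \eqref{eq:res} follows.

An almost periodic solution is a limit solution of itself, hence a standing wave. If $u$ is real, then $\mathcal K\subset\{\pm(\phi,0)\}$, so $\mathcal K$ is a point. If moreover $-\Delta+V+m^2\ge0$, pairing the stationary equation with $\phi$ gives $\phi=0$.
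\end{proof}

\section{Proof of Proposition \ref{prop:comp}}\label{sec:disp}

\subsection{Linear estimates}

Let $B=\sqrt{-\Delta+m^2}$. Let $P_\kappa$, $\kappa=1,\frac12,\frac14,\dots$, be a Littlewood--Paley decomposition in which $P_1$ covers all frequencies $\gtrsim1$. For $w=e^{\pm\im tB}w_0$ with $\|w_0\|_2=1$ we have the classical Strichartz and smoothing estimates
\begin{align}
&\|B^{-1}w\|_{L^pL^6}\lesssim1\quad(2<p\le\infty),&&\|B^{-1}P_\kappa w\|_{L^3L^{12}}\lesssim\kappa^{7/12},\label{eq:str}\\
&\|\jb x^{-1}w\|_{L^2L^2}\lesssim1,&&\|\jb x^{-(1+\delta)/2}P_\kappa w\|_{L^2L^2}\lesssim\kappa^{-1/2}.\label{eq:sm}
\end{align}
The kernel of $e^{\im tB}$ is $O(\jb t^{-3/2})$ at bounded frequencies, and it is $O(N^3\jb{Nt}^{-1}\jb{t/N}^{-1/2})$ at frequency $N\ge1$, see \cite{GV}. Interpolation with $L^2$ gives
\begin{equation}\label{eq:L12}
\int_\R\|B^{-1}e^{\im tB}\|_{W^{1,12/11}\to L^{12}}\,dt\lesssim\sum_{N\ge1\text{ dyadic}}N^{-1/6}<\infty .
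\end{equation}

Let $H=-\Delta+U$, and let $E_H'$ be its spectral density. The potential $U$ is positive, repulsive and a symbol of order $-a>-2$. Hence there is an $N_0$ such that $\jb x^{-N_0}E_H'(\lambda)\jb x^{-N_0}$ is $C^4$ on all of $\R$, including $\lambda=0$, and
\begin{equation}\label{eq:nak}
\|\jb x^{-N_0}\partial_\lambda^jE_H'(\lambda)\jb x^{-N_0}\|_{L^2\to L^2}\lesssim\jb\lambda^{-(j+1)/2},\qquad j\le4 .
\end{equation}
This is due to Nakamura \cite{Na} near $\lambda=0$. See \cite{Is,Je} for the other energies.

\begin{lemma}\label{lem:lin}
Let $(w,\dot w)=S_U(t)\mathbf w$, and set $\mathbf c(g)=\int S_U(-t)(0,g(t))\,dt$.
\begin{itemize}
\item[\textup{(1)}] There is $\mathbf w_+$ such that $S_U(t)\mathbf w-S(t)\mathbf w_+\to0$ in $\E$ as $t\to+\infty$.
\item[\textup{(2)}] $\|\mathbf c(g)\|\lesssim\|g\|_{L^{21/11}W^{1,6/5}}$.
\item[\textup{(3)}] If $g$ and $h$ are supported in unit time intervals at distance $d$, then
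\[
|\jb{\mathbf c(g),\mathbf c(h)}|\lesssim\jb d^{-4}\|\jb x^{N_0}g\|_{L^2L^2}\|\jb x^{N_0}h\|_{L^2L^2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $\|\mathbf w\|=1$ and that $\mathbf w$ has $H$-spectrum in $[\kappa^2,4\kappa^2]$ with $\kappa<1$, or in a bounded subset of $[1,\infty)$ if $\kappa=1$. For bounded $f$, Hardy's inequality gives $|\M|\lesssim\kappa$. We use \eqref{eq:mor} first with $f=r/\jb r$, for which $f'''+4f''/r=-15\jb r^{-7}$, and then with $f=\int_0^r\jb\xi^{-1-\delta}d\xi$. We obtain
\[
\iint\jb x^{-1-a}|w|^2+\jb x^{-1-\delta}|\nabla w|^2\lesssim\kappa .
\]
Let $e=\jb x^{-1-\delta}\jb{x/R}^{-2}$. Since $Hw=-(\partial_t^2+m^2)w$, the Plancherel theorem in $t$ gives
\[
\kappa^2\iint e|w|^2\le\Re\iint e\,\overline w\,Hw=\iint e\,(|\nabla w|^2+U|w|^2)-\tfrac12(\Delta e)|w|^2\lesssim\kappa .
\]
Letting $R\to\infty$ and interpolating between the two weighted bounds for $w$, we get $\|\jb xUw\|_{L^2L^2}\lesssim\kappa^{-2\delta}$.

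Now treat $Uw$ as a source for the free equation. By the dual of \eqref{eq:sm} we obtain (1) for these data, and by density for all data. By \eqref{eq:str} and the Christ--Kiselev lemma \cite{CK}, we also have $\|B^{-1}\dot w\|_{L^{2.01}L^6}\lesssim\kappa^{-2\delta}$. On the other hand $\|B^{-1}\dot w\|_{L^\infty L^6}\lesssim\kappa$ by Sobolev embedding. As $\delta\le1/100$, the norm of $B^{-1}\dot w$ in $L^{21/10}L^6$ is bounded by a positive power of $\kappa$. Summing over $\kappa$ and using duality we get (2).

Finally, $\jb{\mathbf c(g),\mathbf c(h)}=\int_\R\jb{|\tau|E_H'(\tau^2-m^2)\widehat g(\tau),\widehat h(\tau)}\,d\tau$. By \eqref{eq:nak}, the weighted operator in this integral has four bounded derivatives in $\tau$. Four integrations by parts give (3).
\end{proof}

\subsection{Estimate in the exterior region}

Fix a solution $u$ and an integer $n\ge\max(5,4N_0)$. Let $f=(r/(L+r))^n$, with $L=L(t)$ as in \eqref{eq:L}.

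\begin{lemma}\label{lem:ext}
There are $T$ and $C$ such that $\|fu\|_{L^3([T,\infty),L^{12})}\le C$ for all $t_0\in\R$ and $L_0\ge1$.
\end{lemma}

\begin{proof}
We first show that the free waves in \eqref{eq:sm} satisfy
\begin{equation}\label{eq:moving}
\iint f'\,|P_\kappa w|^2\,dx\,dt\lesssim\kappa^{-1}.
\end{equation}
Where $L(t)\le1/\kappa$ we have $f'\lesssim\kappa^{-1}\jb x^{-2}$, and we use \eqref{eq:sm}. On each of the at most two intervals where $L(t)\ge1/\kappa$, we apply \eqref{eq:vir} to the free waves $w^i=\kappa\partial_i\Delta^{-1}P_\kappa w$, which have bounded energy. There $|\M|\lesssim\kappa$, $\int\dot L^2/L\,dt\lesssim\kappa$ and $fr^{-3}\lesssim\kappa\jb x^{-2}$. Hence $\iint f'|\nabla w^i|^2\lesssim\kappa$. Since $\kappa P_\kappa w=\sum\partial_iw^i$, we get \eqref{eq:moving}.

The function $v=fu$ solves $(\Box+m^2)v=g_1+g_2+g_3-f|u|^2u$, where
\[
g_1=2\dot f\dot u+\ddot fu,\qquad g_2=-2f'u_r-(\Delta f)u,\qquad g_3=-Vfu .
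\]
The r.h.s. of \eqref{eq:P} is $O(1)$. Moreover $\jb x(|\dot f|+|\ddot f|)\lesssim L^{(1-n)/2}$ and $f\jb x^{-2}\lesssim f'$. Therefore the following functions are bounded in $L^2L^2$, uniformly in $t_0$ and $L_0$:
\[
\jb xg_1,\qquad(f')^{-1/2}g_2,\qquad\jb x^{(1-\delta)/2}g_3,\qquad\jb x^{1-\delta}\nabla g_3 .
\]
For given $\kappa$, write $g_3=g_4+g_5$ with $g_5=\chi(\kappa^3r)g_3$. Then
\[
\|\jb x^{(1+\delta)/2}g_4\|_{L^2L^2}\lesssim\kappa^{-3\delta},\qquad\|\jb x^{(1+\delta)/2}\nabla g_5\|_{L^2L^2}\lesssim\kappa^{3(1-3\delta)/2}\le\kappa .
\]
We combine \eqref{eq:str} with the duals of \eqref{eq:sm} and \eqref{eq:moving}, using the Christ--Kiselev lemma and writing $g_5=\Delta^{-1}\mathrm{div}\nabla g_5$. The Duhamel term of $P_\kappa(g_1+g_2+g_3)$ is then $O(\kappa^{7/12-1/2-3\delta})$ in $L^3L^{12}$, and this is summable in $\kappa$. The data of $v$ at time $T$ contribute $O(1)$ by \eqref{eq:str}.

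For the nonlinear term we use $f'\lesssim f/r$ and Hardy's inequality:
\[
\|f|u|^2u\|_{W^{1,12/11}}\lesssim\|uv\|_{12/5}\lesssim\|u\|_{L^3(r>R)}\|v\|_{12}+(R/L)^n\|u\|_{12}.
\]
By \eqref{eq:L12} and \eqref{eq:locstr}, on every bounded interval $I=[T,T']$ we obtain
\[
\|v\|_{L^3(I,L^{12})}\le C_R+C\sup_{t\ge T}\|u(t)\|_{L^3(r>R)}\,\|v\|_{L^3(I,L^{12})}.
\]
By \eqref{eq:small} we can fix $R$ and $T$ so that the last term is absorbed.
\end{proof}

\subsection{The double Duhamel argument}

We write $(\Box+m^2+U)u=F+G$, where
\[
F=-\chi(r/L)|u|^2u,\qquad G=-(V-U)u-(1-\chi(r/L))|u|^2u .
\]
Since $f\gtrsim1$ for $r\ge L/2$, we have
\[
\|F\|_{W^{1,6/5}}\lesssim\|u\|^2_{L^6(r>L/2)}\lesssim\|fu\|_{12}^{11/7}\,\|u\|^{3/7}_{L^{36/17}(r>L_0/2)}.
\]
Let $\epsilon>0$. By Lemma \ref{lem:ext} and \eqref{eq:small}, we can fix $L_0$ and increase $T$ so that the norm of $F$ in $L^{21/11}([T,\infty),W^{1,6/5})$ is at most $\epsilon$, for every $t_0$. By Lemma \ref{lem:lin}(2), the Duhamel integral of $F$ over any subinterval of $[T,\infty)$ converges in $\E$ and is $O(\epsilon)$. By the choice of $n$,
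\begin{equation}\label{eq:G}
\|\jb x^{N_0}G(t)\|_2\lesssim L(t)^{N_0}\le C(L_0)\jb{t-t_0}^{1/2}.
\end{equation}

The vectors $\mathbf c(h)$ with $h\in C_c^\infty(\R^4)$ are dense in $\E$. Indeed, a vector orthogonal to all of them generates a solution with $\dot w=0$, hence it vanishes. Testing against these vectors and using Lemma \ref{lem:lin}(3) and \eqref{eq:G}, we see that $S_U(-t)\bu(t)$ has a weak limit $\mathbf v_+$. Lemma \ref{lem:lin}(1) provides $\bu_+$. It also shows that $S_U(t)\rightharpoonup0$, so that $\mathbf r(t_j)\rightharpoonup\mathbf\Phi$. It remains to prove that $\|\mathbf r(t_j)\|\to\|\mathbf\Phi\|$.

Let $G_j$ be the function $G$ for $t_0=t_j$, set equal to $0$ for $t<T$. Define
\[
\mathbf c_{j,k}=\mathbf c\big(1_{[k,k+1]}\,G_j(t_j+\cdot)\big),\qquad\mathbf C_j^+=\sum_{k\ge0}\mathbf c_{j,k},\qquad\mathbf C_j^-=\sum_{k<0}\mathbf c_{j,k}.
\]
By the Duhamel formula the partial sums are bounded, uniformly in $j$ and in $\epsilon\le1$. The sums converge weakly, and
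\begin{equation}\label{eq:dd}
\mathbf r(t_j)=-\mathbf C_j^++O(\epsilon),\qquad\mathbf r(t_j)=\mathbf C_j^-+S_U(t_j)\big(S_U(-T)\bu(T)-\mathbf v_+\big)+O(\epsilon).
\end{equation}
Since $S_U(-t_j)\mathbf r(t_j)\rightharpoonup0$, this gives
\[
\|\mathbf r(t_j)\|^2=-\jb{\mathbf C_j^+,\mathbf C_j^-}+O(\epsilon)+o(1).
\]
For fixed $k$, the functions $G_j(t_j+\cdot)$ converge in $L^2([k,k+1]\times\R^3)$, so $\mathbf c_{j,k}$ has a strong limit $\mathbf c_k$. By Lemma \ref{lem:lin}(3) and \eqref{eq:G},
\[
|\jb{\mathbf c_{j,k},\mathbf c_{j,k'}}|\le C(L_0)\jb k^{1/2}\jb{k'}^{1/2}\jb{k-k'}^{-4},
\]
which is summable over $k\ge0>k'$. Similarly $|\jb{\mathbf c_{j,k},\mathbf c(h)}|\le C(L_0,h)\jb k^{-7/2}$. Let $\mathbf C^\pm$ be the corresponding weak sums of the $\mathbf c_k$. By dominated convergence, $\mathbf C_j^\pm\rightharpoonup\mathbf C^\pm$ and $\jb{\mathbf C_j^+,\mathbf C_j^-}\to\jb{\mathbf C^+,\mathbf C^-}$. Taking weak limits in \eqref{eq:dd} we find $\mathbf\Phi=\mp\mathbf C^\pm+O(\epsilon)$. Hence $\|\mathbf r(t_j)\|^2=\|\mathbf\Phi\|^2+O(\epsilon)+o(1)$. Since $\epsilon$ is arbitrary, Proposition \ref{prop:comp} is proved. \qed

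\appendix

\section{Proof of Lemma \ref{lem:titch}}\label{app}

By Proposition \ref{prop:attr} and the equation, $u$ is smooth with bounded derivatives. Let $\Omega=\{r>\rho_*\}$. By hypothesis, for $x\in\Omega$ the Fourier transform of $u(\cdot,x)$ is supported in $\{\tau^2\le m^2+\gamma\}$. Let $\Omega'\subset\Omega$ be the open set where $u(\cdot,x)\not\equiv0$. For $x\in\Omega'$ let $[\tau_-(x),\tau_+(x)]$ be the convex hull of this support.

The function $\tau_+$ is lower semicontinuous, so it is continuous at a dense set of points. At such a point the time spectrum of $\Delta u$ lies in $(-\infty,\tau_+]$, and by \eqref{eq:KG} so does that of $u^2\overline u$. The Titchmarsh theorem states that convex hulls of compact supports add under convolution. So the maximum of the latter spectrum is $2\tau_+-\tau_-$, and hence $\tau_+=\tau_-$. As $u$ is bounded, we get $u(t,x)=e^{\im\omega(x)t}\phi(x)$ at these points, and by continuity on all of $\Omega'$.

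Here $\phi=u(0)$, and $\omega=\dot u(0)/(\im\phi)$ is smooth on $\Omega'$. The coefficient of $t^2$ in \eqref{eq:KG} shows that $\nabla\omega=0$. Let $\omega_0$ be one of the values of $\omega$, or $0$ if $\Omega'$ is empty, and set $w=\dot u-\im\omega_0u$. On $\Omega'$, the function $w(0)$ is locally a constant multiple of $\phi$. So $|\Delta w(0)|\le C|w(0)|$ on $\Omega'$, and by continuity on $\Omega$. Since $w(0)$ vanishes on an open subset, it vanishes on $\Omega$ by unique continuation. Thus $\omega\equiv\omega_0$, and $w=0$ on $\R\times\Omega$.

The function $w$ solves the linearization of \eqref{eq:KG} at $u$, so $|\Box w|\le C|w|$. For $g\in C_c^\infty(\R^4)$ supported in $r\le\rho_*$ and for $\lambda>0$ we have
\begin{equation}\label{eq:planar}
\lambda\|e^{\lambda x_1}g\|_{L^2(\R^4)}\le2\rho_*\|e^{\lambda x_1}\Box g\|_{L^2(\R^4)}.
\end{equation}
Indeed, after a Fourier transform in $(t,x_2,x_3)$, the conjugated operator is $-(\partial_1-\lambda-\mu)(\partial_1-\lambda+\mu)$ with $\Re\mu\ge0$. The first factor is bounded below by $\lambda$. The second is bounded below by $1/(2\rho_*)$, by the Poincar\'e inequality.

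Apply \eqref{eq:planar} to $g=(1-\chi(|t|/T))w$, with $\lambda>4C\rho_*$ fixed. The commutator with the cutoff is $O(T^{-1/2})$ in $L^2(\R^4)$, so $\|e^{\lambda x_1}g\|_{L^2(\R^4)}=O(T^{-1/2})$. Letting $T\to\infty$ we get $w=0$, that is, $u$ is a standing wave. \qed

\end{document}
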